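# Approximate EFX with polylogarithmically many unallocated goods

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every instance with $n$ agents and additive valuations has a $(1-\varepsilon)$-EFX allocation that leaves only $O(\varepsilon^{-13}\log^6(n/\varepsilon))$ goods unallocated. Such an allocation can be found in expected polynomial time. The best previous bound was $O(\sqrt{n/\varepsilon})$, which is the limit of the rainbow-cycle method.

## 1. Introduction

There are $n$ agents with nonnegative additive valuations $v_i$ over $m$ indivisible goods. An *allocation* is a family of disjoint bundles $X_1,\dots,X_n$. The unallocated goods form the *pool* $P$, and $u_i=v_i(X_i)$ is the *utility* of agent $i$. The allocation is *$\alpha$-EFX* if
$$u_i\ge\alpha\,v_i(X_j\setminus\{g\})\qquad\text{for all } i,j \text{ and all } g\in X_j .$$
EFX means $1$-EFX.

### Previous results

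An EFX allocation with an empty pool exists for three additive agents [7] and need not exist for submodular valuations [2]. The additive case is open for $n\ge4$. With an empty pool, the factor $0.618$ [3] was only recently improved, to an announced $1/\sqrt2$ [11]. Exact EFX is possible with $n-1$ unallocated goods [9], and even with $n-2$ [5, 14].

Chaudhury, Garg, Mehlhorn, Mehta and Misra [8] showed that sublinearly many unallocated goods suffice for $(1-\varepsilon)$-EFX, by a reduction to the rainbow cycle number. For fixed $\varepsilon$, the bounds are as follows.

| Unallocated goods | Source |
|---|---|
| $O(n^{4/5})$ | Chaudhury et al. [8] |
| $n^{2/3+o(1)}$ | Berendsohn, Boyadzhiyska and Kozma [4] |
| $O(\sqrt{n\log n})$ | Akrami et al. [1]; Chashm Jahan et al. [6] |
| $O(\sqrt n)$ | Sivashankar [15] |
| $O(\log^6 n)$ | **this paper** |

HV, Mehta and Nimbhorkar [12] showed that in the rainbow-cycle reduction, $n$ can be replaced by the number of distinct valuations. Sivashankar's bound $O(\sqrt{n/\varepsilon})$ is the best that the reduction can give [15].

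### The new result

**Theorem 1.** *For every $\varepsilon\in(0,1/2]$, every additive instance with $n$ agents has a $(1-\varepsilon)$-EFX allocation with*
$$O\big(\varepsilon^{-13}\log^6(n/\varepsilon)\big)$$
*unallocated goods. For rational valuations, a randomized algorithm finds one in expected time polynomial in the input size and $1/\varepsilon$.*

A bound of zero for every $\varepsilon$ would be equivalent to the existence of complete EFX allocations, since an instance has finitely many allocations.

Theorem 1 concerns the number of unallocated goods. The rainbow-cycle procedure also limits envy towards the pool and can preserve Nash welfare. We claim neither property, and our dependence on $\varepsilon$ is worse. We have not optimized the exponents.

### Why a new method is needed

The earlier procedures start from an arbitrary $(1-\varepsilon)$-EFX allocation and make Pareto improvements. No such procedure can beat $\sqrt n$.

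**Proposition 2.** *For every $p\ge1$ there is an instance with $(p+1)^2$ agents and an EFX allocation with the following property. For $\alpha>2/3$, every $\alpha$-EFX allocation in which nobody is worse off leaves $p$ goods unallocated.*

*Proof.* Let $s$ range over $\mathbb Z_{p+1}$ and $j$ over $\{1,\dots,p\}$. The pool is $\{g_1,\dots,g_p\}$.

- Agent $s$ holds $\{y_s,d_s\}$. She values each of these at 1 and each $h_{s,j}$ at 3.
- Agent $(s,j)$ holds $h_{s,j}$. She values it at 4 and each of $y_{s-1},g_j$ at 3.

All other values are 0. This allocation is EFX.

Consider an allocation in which nobody is worse off. If $s$ holds some $h_{s,j}$, then $(s,j)$ must hold $y_{s-1}$ and $g_j$, so $s-1$ must hold some $h_{s-1,k}$. Continuing around the cycle needs $p+1$ of the goods $g_j$, which is impossible. So each $s$ keeps $y_s,d_s$ and has utility 2, and each $(s,j)$ keeps $h_{s,j}$. Giving $g_j$ to $(s,k)$ now violates $\alpha$-EFX for $s$. Giving it to $s-1$ violates $\alpha$-EFX for $(s,j)$. ∎

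We avoid such dead ends by maintaining a *reserve*: a collection of agents, each of whom would gladly trade her bundle for part of the pool. One trade lets us shift bundles along a chain and free a nearly unenvied bundle.

If many pool goods cannot be added to the freed bundle, additivity forces many different agents to be responsible, and these agents form a new reserve. So at an allocation of maximum welfare among those with a reserve, each such bundle accepts almost any pool good. We then hand out goods one at a time. A counting argument shows that the reserve survives until enough bundles have been found to share the rest of the pool.

We use envy-cycle elimination from [13], minimal envied sets from [9], and the idea of counting the pool goods valuable to each agent from [8]. We also use the maximum-product normalization of [10], in the form given in [11].

## 2. Preliminaries

Throughout, $\delta\le1/20$ and $1/\delta$ is a positive integer. The main work is the following statement, in which $c$ is an absolute constant.

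**Proposition 3.** *Every additive instance with $m\ge2$ goods has a $(1+10\delta)^{-1}$-EFX allocation with at most $c\,\delta^{-13}\ln^6m$ unallocated goods.*

*Proof of the existence part of Theorem 1, given Proposition 3.* Let $\delta=1/\lceil10/\varepsilon\rceil$. Choose an integer $N=O((n/\delta)^{14})$ with
$$N>n/\delta+c\,\delta^{-13}\ln^6(nN).$$
If $m\le N$, apply Proposition 3 directly (the case $m\le1$ is trivial). Otherwise let each agent select her $N$ best goods, and apply Proposition 3 to the at most $nN$ selected goods.

More than $n/\delta$ of agent $i$'s selected goods are allocated, so some bundle contains at least $1/\delta+1$ of them. Every unselected good $g$ therefore satisfies $v_i(g)/\delta\le(1+10\delta)u_i$, and hence $v_i(g)\le2\delta u_i$.

Allocate the unselected goods as in [13]: rotate bundles along envy cycles until some bundle is unenvied, add a good to that bundle, and repeat. Utilities never decrease, and an enlarged bundle is worth at most $(1+2\delta)u_i$ to each agent $i$. The allocation thus stays $(1+10\delta)^{-1}$-EFX, and $(1+10\delta)^{-1}\ge1-\varepsilon$. ∎

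### Parameters

The rest of Sections 2–5 proves Proposition 3. Put
$$L=\lceil20\ln m\rceil,\quad \eta=\frac{\delta^3}{60L},\quad K=\frac2\eta,\quad \tau=\frac{\delta}{2L},\quad q=\frac6\delta,\quad \ell=\frac2\delta,\quad D=\frac L\delta,$$
$$M=6\ell D,\qquad H=qM,\qquad J=6MKHD,\qquad B=\frac{20LJ}\delta .$$
We will leave at most
$$C=4KM+(H+1)B+K=O(\delta^{-13}L^6)$$
goods unallocated. Note that $(1+\delta)^{D-1}\ge2^{L-1}>2m^3$.

We may assume $m>C$, since otherwise we can allocate nothing. We may assume $m>n$, since otherwise we can give the goods to distinct agents. We may also assume that all values $v_i(g)$ are positive, because for fixed $n,m,\delta$ the valuation profiles that admit the desired allocation form a closed set.

### Balanced partitions

**Lemma 4.** *Let $A$ be a set of goods and let $1\le h\le m$. Given at most $2n$ functions $\phi:A\to[0,1]$, extended additively, there is a partition of $A$ into $h$ possibly empty parts such that, for every part $Z$ and every $\phi$,*
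$$\frac{\phi(A)}{2h}-L\ \le\ \phi(Z)\ \le\ \frac{3\phi(A)}{2h}+L .$$

*Proof.* Assign the goods to parts independently and uniformly. Put $\mu=\phi(A)/h$ and $t=\mu/2+L$. Bernstein's inequality gives
$$\Pr\big[|\phi(Z)-\mu|>t\big]\le2e^{-t^2/(2\mu+2t/3)}\le2e^{-t/5}\le2m^{-4}.$$
There are at most $2m^2$ pairs $(Z,\phi)$, so the failure probability is at most $4/m^2\le1/2$. ∎

### Normalization

Take a matching $i\mapsto a_i$ of all agents to distinct goods that maximizes $\sum_i\ln v_i(a_i)$. By linear programming duality, there are $y_i\in\mathbb R$ and $z_g\ge0$ with $y_i+z_g\ge\ln v_i(g)$, with equality on the matching, and with $z_g=0$ for unmatched goods.

Multiply $v_i$ by $e^{-y_i}$, which does not affect $\alpha$-EFX, and put $\pi(g)=e^{z_g}$. Then
$$v_i(g)\le\pi(g),\qquad v_i(a_i)=\pi(a_i)\ge1,\qquad \pi(g)=1\ \text{ for unmatched } g. \tag{1}$$

Call agent $i$ *cheap* if $\pi(a_i)\le m/\delta$. Given an allocation, say that $i$ **wants** a set $S$ if $v_i(S)>(1+\delta)u_i$. A set is *wanted* if some agent wants it. "Minimal" always refers to inclusion.

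**Lemma 5.** *If fewer than $M$ agents are cheap, then some $(1+\delta)^{-1}$-EFX allocation leaves fewer than $M$ goods unallocated.*

*Proof.* We follow [8, 9]. Among the $(1+\delta)^{-1}$-EFX allocations with $u_i\ge\pi(a_i)$ for all $i$, maximize $\sum_iu_i$. The matching is one such allocation. By (1), $\pi(P)\le m$. By maximality, the ordinary envy graph is acyclic.

For each envied agent $j$, fix an agent $\sigma(j)$ who envies $j$. Let $U$ be the set of unenvied agents reached by iterating $\sigma$ from a cheap agent or from agent 1. Then $1\le|U|\le M$.

Suppose $|P|\ge M$, and choose distinct goods $g_s\in P$ for $s\in U$. The set $X_s\cup\{g_s\}$ is wanted, since otherwise we could give it to $s$. Let $Y_s$ be a minimal wanted subset, and let $\sigma(s)$ be an agent who wants it. Since $X_s$ is unenvied,
$$\delta u_{\sigma(s)}<v_{\sigma(s)}(g_s)\le m,$$
so $\sigma(s)$ is cheap.

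Iterating $\sigma$ from agent 1 therefore leads to a cycle. For each $j$ on the cycle, give $\sigma(j)$ the set $Y_j$ if $j\in U$, and $X_j$ otherwise. This preserves $(1+\delta)^{-1}$-EFX and raises every utility on the cycle, a contradiction. ∎

From now on, fix a set $N_0$ of exactly $M$ cheap agents.

## 3. Flat sets

Given an allocation, call a set $S$ **flat** if for every agent $i$,
$$v_i(S)\le(1+7\delta)u_i\qquad\text{and}\qquad\sum_{g\in S}\big(v_i(g)-\eta u_i\big)^+\le(1+6\delta)u_i. \tag{2}$$
Here $x^+=\max(x,0)$.

Unwanted sets are flat, and so are subsets of flat sets. A flat set stays flat when utilities rise, and it is worth less than $2u_i$ to each agent with $u_i>0$.

A good $g$ is **significant** for $i$ if $v_i(g)>\eta u_i$.

**Lemma 6.** *Suppose $|S|>K$ and every proper subset of $S$ is worth at most $(1+6\delta)u_i$ to every agent $i$. Then $S$ is flat. In particular, a minimal wanted set is flat or has at most $K$ goods.*

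*Proof.* Let $g$ be the least valuable good of $S$ for $i$. Then $v_i(g)\le v_i(S\setminus\{g\})/K\le\eta u_i$. So $g$ contributes nothing to the sum in (2), and $v_i(S)\le(1+6\delta+\eta)u_i$. ∎

Let $X$ be flat. A set $G$ disjoint from $X$ is **bad for $X$** if $|G|\le5L$ and at least one of the following holds:

- **(B1)** $X$ is unwanted and $X\cup G$ is not flat.
- **(B2)** $v_i(X\cup G)>(1+8\delta)u_i$ for some $i$.

The empty set is never bad. The next lemma turns each bad set into a set that some agent would trade for. Each resulting set is small or close to one of $q$ fixed sets.

**Lemma 7.** *Suppose all utilities are positive and $X$ is flat. There are sets $T_0,\dots,T_{q-1}\subseteq X$ with the following property. For every $G$ that is bad for $X$, there are an agent $w$ and a set $S\subseteq X\cup G$ such that*

1. *$G$ contains a good that is significant for $w$;*
2. *$v_w(S)>(1+6\delta)u_w$;*
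3. *either $|S|\le2K$, or $S$ is flat and, for some $k$, $T_k\subseteq S$ and $|S\setminus T_k|\le K$.*

*Proof.* Define additive functions by
$$\rho_i(g)=v_i(g)/u_i,\qquad \rho_i^t(g)=\min(\rho_i(g),t),\qquad e_i(g)=(\rho_i(g)-\eta)^+ .$$
Thus $\rho_i=e_i+\rho_i^\eta$, and flatness means $\rho_i\le1+7\delta$ and $e_i\le1+6\delta$ for all $i$.

Apply Lemma 4 to the functions $\rho_i^\tau/\tau$ and $\rho_i^\eta/\eta$. We obtain a partition $Z_1,\dots,Z_q$ of $X$ such that, for all $i$ and $k$,
$$\rho_i^\tau(Z_k)\le\frac3q+L\tau=\delta,\qquad \rho_i^\eta(Z_k)\ge\frac{\rho_i^\eta(X)}{2q}-L\eta. \tag{3}$$
Put $T_k=Z_1\cup\dots\cup Z_k$, so that $T_0=\emptyset$ and $T_q=X$. Fix a bad set $G$.

Suppose first that $e_w(X\cup G)>1+6\delta$ for some $w$. Then $e_w(G)>0$, which is assertion 1. Let $S$ consist of the goods of $X\cup G$ that are significant for $w$. Then $\rho_w(S)>1+6\delta$ and $|S|\le2/\eta+5L\le2K$, as required.

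Now assume $e_i(X\cup G)\le1+6\delta$ for all $i$. Define
$$f(k)=\max\big\{\rho_i(T_k\cup Y\cup G):\ i\text{ an agent},\ Y\subseteq X,\ |Y|\le4L/\delta\big\}.$$
The function $f$ is nondecreasing. We have $f(0)\le1+6\delta+(4L/\delta+5L)\eta\le1+7\delta$. We also have $f(q)>1+7\delta$, because $G$ is bad.

*Removing one part costs at most $\delta$.* We claim that for all $i$, all $k<q$ and all $Y\subseteq X$ with $|Y|\le4L/\delta$, there is $Y'\subseteq X$ with $|Y'|\le4L/\delta$ and
$$\rho_i(T_k\cup Y'\cup G)\ge\rho_i(T_{k+1}\cup Y\cup G)-\delta. \tag{4}$$
Let $A=(Z_{k+1}\cup Y)\setminus T_k$. Let $Y'$ consist of $i$'s best $4L/\delta$ goods in $A$, or all of $A$ if it is smaller. At most $2/\tau=4L/\delta$ goods of $X$ have $\rho_i(g)>\tau$. Hence
$$\rho_i(A\setminus Y')=\rho_i^\tau(A\setminus Y')\le\rho_i^\tau(A\setminus Y)\le\rho_i^\tau(Z_{k+1})\le\delta,$$
which proves (4).

*Choice of $w$ and $S$.* Let $k$ be the largest index with $f(k)\le1+7\delta$, so $k<q$. Let $(w,Y)$ attain $f(k+1)$. Then
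$$\rho_w(T_{k+1}\cup Y\cup G)>1+7\delta. \tag{5}$$
Take $Y'$ from (4), and put $S=T_k\cup Y'\cup G$. Then $\rho_w(S)>1+6\delta$ and $|S\setminus T_k|\le K$. The set $S$ is flat, by $f(k)\le1+7\delta$ and our assumption on the $e_i$.

*Assertion 1.* Suppose no good of $G$ is significant for $w$. In case (B1) we get $\rho_w(X\cup G)\le1+\delta+5L\eta$, contradicting (5).

In case (B2) we have $f(q)>1+8\delta$, so $f(q-1)>1+7\delta$ by (4). Hence $T_{k+1}\subseteq X\setminus Z_q$. Note that $(L+|Y|+|G|)\eta\le5L\eta/\delta=\delta/(2q)$. By (3),
$$\begin{aligned}\rho_w(T_{k+1}\cup Y\cup G)&\le e_w(X)+\Big(1-\frac1{2q}\Big)\rho_w^\eta(X)+\frac\delta{2q}\\&=\Big(1-\frac1{2q}\Big)\rho_w(X)+\frac{e_w(X)+\delta}{2q}\ \le\ 1+7\delta.\end{aligned}$$
This again contradicts (5). ∎

## 4. Reserves

### Admissible allocations

A bundle $X_j$ is **rigid** if it has at most $K$ goods, no proper subset of it is wanted, and
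$$v_i(X_j)\le u_j\quad\text{for every agent $i$ who wants } X_j. \tag{6}$$
Condition (6) compares different agents, using the scale fixed in (1).

An allocation is **admissible** if every bundle is flat or rigid, and $u_i\ge\pi(a_i)$ for all $i\notin N_0$. An admissible allocation is $(1+7\delta)^{-1}$-EFX. By (1), it also satisfies
$$v_i(P)\le\pi(P)\le m+\sum_{j\in N_0}\pi(a_j)\le m+Mm/\delta\le m^2\qquad\text{for all } i. \tag{7}$$

The **claimant** of a wanted set $S$ is the agent with the largest $v_i(S)$ among those who want $S$. Ties are broken by index.

Suppose a reallocation lowers no utility. Then a rigid bundle stays rigid if it keeps its holder or passes to its claimant. Likewise, a minimal wanted set of at most $K$ goods becomes a rigid bundle when it is given to its claimant. Flat sets stay flat whoever holds them. We use these facts to preserve admissibility without further comment.

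### Reserves

A **reserve** of an allocation consists of a set $T$ of goods, $M$ distinct agents called *watchers*, and a set $S_w\subseteq P$ for each watcher $w$. The sets $S_w$ may overlap. We require
$$v_w(S_w)\ge(1+3\delta)\max(u_w,\tfrac12), \tag{8}$$
and that each watcher satisfies at least one of the following conditions:

- **(a)** $|S_w|\le2K$.
- **(b)** $u_w\ge\frac12$, and both $S_w$ and $X_w$ are flat.
- **(c)** $u_w\ge\frac12$, $S_w$ is flat, $T\subseteq S_w$, and $|S_w\setminus T|\le K$.

The *type* of a watcher is the first of these conditions that she satisfies.

An admissible allocation with a reserve exists. Give $\{a_i\}$ to each $i\notin N_0$ and nothing to the agents of $N_0$. The singletons are rigid by (1). The agents $w\in N_0$ are watchers of type (a), with $S_w=\{a_w\}$.

**Let $X^*$ maximize $\sum_iu_i$ among the admissible allocations that have a reserve.** Fix a reserve of $X^*$. Write $u_i^*$ for the utilities of $X^*$ and $P^*$ for its pool.

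**Lemma 8.** *There is a set $Q\subseteq P^*$ with $|Q|\le4KM$ such that*

- *$S_w\subseteq Q$ for each watcher of type (a), and $S_w\setminus T\subseteq Q$ for each watcher of type (c);*
- *$v_i(P^*\setminus Q)\le6Mu_i^*$ for all $i$.*

*Proof.* Let $F=P^*\setminus\bigcup_wS_w$. We consider *exchanges*, in which one agent returns her bundle to the pool and takes a better subset of $F$.

An exchange does not affect the conditions on the other watchers. So an exchange by a non-watcher preserves the reserve. So does an exchange by a watcher whose new utility is below $\frac12$, since she has type (a) and (8) is unchanged. By maximality, no exchange preserves both admissibility and the existence of a reserve.

*Step 1.* Repeatedly delete from $F$ a minimal wanted set of at most $K$ goods, as long as one exists. The claimant of each deleted set is a watcher, since otherwise she could take it.

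Suppose a watcher is the claimant of three deleted sets. Let her take the one she values least. If her new utility is at least $\frac12$, the union of the other two sets satisfies (8) and (a). This contradicts maximality.

So at most $2M$ sets are deleted. Call the remainder $F'$.

*Step 2.* Repeatedly delete from $F'$ a minimal set among those worth more than $(1+6\delta)u_i^*$ to some agent $i$, and label it with such an agent. Each deleted set is wanted, so by Step 1 it has more than $K$ goods. It is therefore flat by Lemma 6. Its label is a watcher, since otherwise that agent could take it.

Suppose two deleted sets $S,S'$ have the same label $w$. List $S$ in decreasing order of $v_w$, and let $S''$ be the shortest prefix that $w$ wants. This prefix has more than $K$ goods, so its last good is worth at most $(1+\delta)u_w^*/K$ to $w$. Hence $v_w(S'')\le(1+2\delta)u_w^*$.

Let $w$ take the flat set $S''$. If her new utility is at least $\frac12$, then $S'$ satisfies (8) and (b), because $(1+2\delta)(1+3\delta)\le1+6\delta$. This contradicts maximality.

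So at most $M$ sets are deleted in Step 2, and $v_i(F')\le2(M+1)u_i^*$ for all $i$.

Let $Q$ consist of the goods required by the first assertion and the goods deleted in Step 1. Then $|Q|\le4KM$. The set $P^*\setminus Q$ is covered by $F'$ and at most $M$ flat sets $S_w$, so $v_i(P^*\setminus Q)\le(4M+2)u_i^*$. ∎

If $P^*=Q$, we are done. Otherwise Lemma 8 shows that every $u_i^*$ is positive.

Call an admissible allocation a **continuation** if $u_i\ge u_i^*$ for all $i$ and $Q\subseteq P\subseteq P^*$. A continuation need not have a reserve. For a continuation we write $R=P\setminus Q$, so that
$$v_i(R)\le6Mu_i\qquad\text{for all } i. \tag{9}$$

### Bundles that can be freed have few bad sets

An **exit** is a pair $(w,S)$, where $S\subseteq P$ and $w$ wants $S$, such that one of the following holds:

- $S$ is flat;
- $S$ is a minimal wanted set of at most $K$ goods, and $w$ is its claimant.

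A **chain** from this exit is a sequence of distinct agents $w=i_0,i_1,\dots,i_r$, with $r\ge0$, in which $i_{j+1}$ is the claimant of $X_{i_j}$.

**Lemma 9.** *In a continuation, consider a chain whose agents hold at most $H$ flat bundles and whose last bundle $X=X_{i_r}$ is flat. Then there is a set $E$ with $|E|\le B$ such that no subset of $R\setminus E$ is bad for $X$.*

*Proof.* Take a maximal family of disjoint subsets of $R$ that are bad for $X$. If it has fewer than $4J/\delta$ members, its union is the required set $E$. Suppose it has at least $4J/\delta$ members. We will contradict the choice of $X^*$.

*Freeing $X$.* Let $(w,S)$ be the exit. We choose $J$ of the bad sets, $G_1,\dots,G_J$, and a set $S'\subseteq S$ disjoint from them.

- If $|S|\le K$, choose $J$ bad sets that miss $S$, and put $S'=S$.
- Otherwise $S$ is flat, so $v_w(S)\le2u_w$. Form $4/\delta$ disjoint groups of $J$ bad sets. The union $U$ of some group has $v_w(S\cap U)\le\delta u_w/2$. Choose this group, and put $S'=S\setminus U$, which is flat.

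In both cases $v_w(S')>(1+\delta/2)u_w$.

Now give $S'$ to $i_0$, give $X_{i_j}$ to $i_{j+1}$ for each $j<r$, and put $X$ in the pool. The resulting allocation $X'$ is admissible and has larger total utility than $X^*$. Its pool contains $X$ and all the sets $G_j$. It remains to find a reserve of $X'$. Below, $u_i$ denotes the utility before this shift.

*Many agents are responsible.* Apply Lemma 7 to $X$. For each $G_j$ we obtain an agent $w_j$ and a set $S_j\subseteq X\cup G_j$. By (9), at most $6M/\eta=3MK$ goods of $R$ are significant for any one agent. The $G_j$ are disjoint, so there are at least $J/(3MK)=2HD$ distinct agents among the $w_j$.

Discard the agents in $N_0$. Each remaining agent has utility at least 1. She also has a significant good in the pool, so by (7) her utility is at most $m^2/\eta\le m^3$.

*Few of them lie on the chain.* If $j<r$ and $X_{i_j}$ is not flat, then it is rigid, and (6) gives
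$$(1+\delta)u_{i_{j+1}}<v_{i_{j+1}}(X_{i_j})\le u_{i_j}.$$
Cut the chain after each agent who holds a flat bundle. This gives at most $H$ segments. Each segment contains at most $D$ agents with utility in $[1,m^3]$. So at least $2HD-M-HD\ge qM$ of the agents $w_j$ lie outside both $N_0$ and the chain.

*The new reserve.* Keep one set $S_j$ for each of these agents. Classify the agents by the index $k$ in Lemma 7, putting those with $|S_j|\le2K$ in class 0. Some class $k$ has at least $M$ agents.

In $X'$, their utilities are unchanged and at least 1, and their sets $S_j$ lie in the pool. Each of them satisfies (8), and either (a) or (c) with $T=T_k$. So $X'$ has a reserve, a contradiction. ∎

## 5. Allocating the pool

A bundle $X$ of a continuation is a **host** if there is a set $E$ with $|E|\le B$ such that
$$v_i(X\cup G)\le(1+8\delta)u_i\qquad\text{for all } i \text{ and all } G\subseteq R\setminus E \text{ with } |G|\le4L .$$
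A host stays a host when utilities rise, when the pool shrinks, and when it changes hands.

The bundle $X$ in Lemma 9 is a host, by (B2). If $X$ is moreover unwanted and $g\in R\setminus E$, then $X\cup\{g\}$ is flat by (B1). It is also a host by (B2), since $4L+1\le5L$.

**Lemma 10.** *Suppose a continuation has $h$ hosts, where $1\le h\le H$. Let $R'\subseteq R$ satisfy $v_i(R')\le\delta hu_i$ for all $i$. Then all but at most $hB$ goods of $R'$ can be added to the hosts so that the allocation is $(1+10\delta)^{-1}$-EFX.*

*Proof.* Use the notation of Lemma 7. By Lemma 4, we can partition $R'$ into $h$ parts $Z$ with
$$\rho_i^\tau(Z)\le\tfrac32\delta+L\tau=2\delta\qquad\text{for all } i .$$
Assign one part $Z$ to each host $X$, and add $Z\setminus E$ to $X$, where $E$ is the exceptional set of $X$.

Fix an agent $i$. The set $G$ of goods in $Z\setminus E$ with $\rho_i(g)>\tau$ has at most $2\delta/\tau=4L$ elements, so $\rho_i(X\cup G)\le1+8\delta$. The other added goods contribute at most $2\delta$. Thus every enlarged bundle is worth at most $(1+10\delta)u_i$ to $i$. The other bundles are unchanged, and no utility decreases. ∎

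### The procedure

Some type contains at least $M/3=2\ell D$ watchers of $X^*$. Fix such a type, and call its watchers *selected*. Put $T^*=T$ if the type is (c), and $T^*=\emptyset$ otherwise. In either case $T^*$ is a flat subset of $P^*$.

Start from $X^*$. We will *mark* bundles. A mark stays with a bundle when the bundle changes hands or receives a good, and every marked bundle will be a flat host.

If the selected type is (b), begin by marking the bundles of $\ell$ selected watchers. These are hosts by Lemma 9, applied to the one-agent chains from the exits $(w,S_w)$. Otherwise begin with no marks.

Repeat the following steps.

1. If the pool is unwanted, **stop (I)**. Otherwise take a minimal wanted set $S\subseteq P$ and its claimant $i_0$. By Lemma 6, $(i_0,S)$ is an exit.

2. Walk along $i_0,i_1,\dots$, where $i_{j+1}$ is the claimant of $X_{i_j}$, until an agent repeats or the current bundle is unwanted. Mark each flat bundle on reaching it. As soon as $H$ bundles are marked in total, **stop (II)**.

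3. If an agent repeats, *rotate*: give each bundle on the cycle to its claimant. Return to step 1.

4. Otherwise the walk ends at an unwanted bundle $X$, which is flat and marked. Take $E$ from Lemma 9. If $R\subseteq E\cup T^*$, **stop (III)**. Otherwise add a good of $R\setminus(E\cup T^*)$ to $X$, and return to step 1.

When step 2 reaches a flat bundle, the chain so far contains at most $H$ flat bundles, because of stopping rule (II). So Lemma 9 applies, and that bundle is a host.

Steps 3 and 4 produce continuations, and they keep marked bundles flat hosts. They strictly increase total utility, so the procedure stops. The set $Q\cup T^*$ stays in the pool throughout.

The next lemma is the reason for condition (6). It holds however many rotations take place.

**Lemma 11.** *Suppose that at some moment fewer than $\ell$ bundles are marked. Then some selected watcher $w$ wants $S_w$, and $S_w\subseteq P$. If the selected type is (c), we can choose $w$ so that she also holds at most $K$ goods.*

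*Proof.* The selected type is (a) or (c), so $S_w\subseteq Q\cup T^*\subseteq P$ for every selected $w$.

An unmarked bundle has never received a good. Whenever it changed hands, it was not flat, so it was rigid and passed to its claimant. By (6), its value to its current holder is at most its value to its holder in $X^*$.

It follows that, for every $\theta$, the number of agents with $u_i>\theta$ exceeds the number with $u_i^*>\theta$ by at most $\ell-1$. No utility has decreased. So at most $\ell-1$ agents have *crossed* $\theta$, meaning that $u_i^*\le\theta<u_i$.

Use the $D$ thresholds $\theta_k=\frac12(1+\delta)^k$, for $0\le k<D$. At most $(\ell-1)D$ agents have crossed one of them, and at most $\ell-1$ agents hold a marked bundle. Since $(\ell-1)(D+1)<2\ell D$, some selected watcher $w$ has crossed no threshold and holds an unmarked bundle.

By (7) and (8), $u_w^*\le m^2\le\theta_{D-1}$. Considering the smallest threshold that is at least $u_w^*$, we get
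$$u_w\le(1+\delta)\max(u_w^*,\tfrac12). \tag{10}$$
Since $(1+\delta)^2<1+3\delta$, inequality (8) for $X^*$ shows that $w$ wants $S_w$.

Suppose $w$ has type (c). Then $u_w^*\ge\frac12$. Taking part in a rotation multiplies an agent's utility by more than $1+\delta$, so by (10) she has taken part in none. Her bundle is unmarked, so it is still $X_w^*$. This bundle was not flat in $X^*$, because $w$ is not of type (b). Hence it was rigid, and it has at most $K$ goods. ∎

### Proof of Proposition 3

We consider the three ways in which the procedure can stop.

**Stop (I).** The pool is unwanted, so at least $\ell$ bundles are marked, by Lemma 11. Also $v_i(R)\le2u_i=\delta\ell u_i$ for all $i$. Apply Lemma 10 with $R'=R$ and $h=\ell$. At most $|Q|+\ell B$ goods remain.

**Stop (II).** There are $H$ hosts, and $v_i(R)\le6Mu_i=\delta Hu_i$ by (9). Apply Lemma 10 with $R'=R$ and $h=H$. At most $|Q|+HB$ goods remain.

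**Stop (III).** Here $P\subseteq Q\cup E\cup T^*$. If $T^*=\emptyset$, at most $|Q|+B$ goods remain. Otherwise the selected type is (c), and there are two cases.

- *At least $\ell$ bundles are marked.* Since $T^*$ is flat, Lemma 10 applies with $R'=R\cap T^*$ and $h=\ell$. At most $|Q|+(\ell+1)B$ goods remain.
- *Fewer than $\ell$ bundles are marked.* Take $w$ from Lemma 11. She returns her at most $K$ goods and takes the flat set $S_w\supseteq T^*$, which she wants. The allocation stays admissible, and at most $|Q|+B+K$ goods remain.

In every case the allocation is $(1+10\delta)^{-1}$-EFX and leaves at most $C$ goods unallocated. This proves Proposition 3, and with it the existence part of Theorem 1. ∎

## 6. The algorithm

**Positive values.** Scale the input values to integers. Replace each value $v$ by $\Lambda v+1$, for an integer $\Lambda>(1/\delta+10)m$. By integrality, every inequality $v_i(S)\le(1+10\delta)v_i(S')$ for the new values implies the same inequality for the old ones.

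Let $V$ be the largest new value. Before normalization, each positive utility lies in $[1,mV]$. Utilities never decrease during the algorithm. So there are only $O(n\delta^{-1}\log(mV))$ *large steps*, meaning steps in which some utility becomes positive or grows by a factor of at least $1+\delta/2$.

**Normalization.** We obtain (1) from the Hungarian method, run with products and quotients in place of sums and differences.

**Few cheap agents.** The proof of Lemma 5 is a local search from the matching. Each cycle of $\sigma$ is a large step. Between large steps, the search adds at most $m$ goods and removes ordinary envy cycles as in [13].

**The main case.** We do not need the maximizer $X^*$. Start from the explicit allocation with a reserve given in Section 4. Run the construction of Lemma 8 and then the procedure of Section 5.

Maximality was used only in Lemmas 8 and 9. Whenever the conclusion of either lemma fails, its proof constructs, by a large step, a Pareto-dominating admissible allocation with a reserve. We then restart from that allocation. Rotations are also large steps, and step 4 is executed at most $m$ times between restarts. So the total number of steps is polynomial.

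**Cost of a step.** Minimal sets are found by greedy deletion. Small wanted sets, bad sets and the maximizers in the definition of $f$ are found by testing each agent's best goods. The partition of Lemma 4 can be checked directly, and a random partition succeeds with probability at least $1/2$.

The expected running time is therefore polynomial in the input size and $1/\varepsilon$. This completes the proof of Theorem 1. ∎

## 7. Open questions

Can the number of unallocated goods be bounded by a function of $\varepsilon$ alone? Can a polylogarithmic pool also be made unenvied? The existence of complete EFX allocations for additive valuations remains open.
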